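\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}

\def\p{\partial}
\def\ddb{i\partial\bar\partial}
\def\Ric{{\rm Ric}}
\def\Rm{{\rm Rm}}
\def\Re{{\rm Re}\,}
\def\KE{\varphi_{KE}}
\def\ho{\widehat\omega}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Exact Curvature Blow-up Rate for Finite Time Collapsing of K\"ahler-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exact curvature blow-up rate and the singularity model of a K\"ahler-Ricci flow which collapses a Fano fibration over a curve, near a K-stable fibre with conical singular points. Only the cohomology class of the initial metric is restricted. For a Lefschetz fibration of dimension $n\ge3$ with K-stable fibres, the rate is $(T-t)^{-2+2/n}$ and the model is a non-flat Calabi-Yau metric on $\mathbb C^n$.
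\end{abstract}

\section{Introduction}

Let $X$ be a closed K\"ahler manifold of dimension $n$, and suppose that the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\p\omega}{\p t}=-\Ric(\omega),\qquad \omega(0)=\omega_0
\end{equation}
becomes singular at a finite time $T$. Z. Zhang \cite{zhang} showed that the scalar curvature must blow up, and that $R\le C(T-t)^{-2}$ if the limiting class is semi-ample. W. Jian and J. Song \cite{js1} have now proved the sharp bound $R\le C(T-t)^{-1}$.

This leaves the full curvature tensor. On surfaces it is of Type I, i.e. $|\Rm|\le C(T-t)^{-1}$, by \cite{chm,cchz,xz}. In higher dimensions it can be of Type II \cite{ltz}. One then wants to know how fast the curvature grows and what the flow looks like where the curvature is largest. We answer both questions for a basic class of Mori fibre spaces.

Throughout, $n\ge3$, and $\Phi:X\to Y$ is a holomorphic map with connected fibres onto a closed Riemann surface such that
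\begin{equation}\label{class}
[\omega_0]-2\pi Tc_1(X)=\Phi^*[\omega_Y]
\end{equation}
for a K\"ahler metric $\omega_Y$.

Call a singular point of a fibre {\it conical of degree $d$} if the germ of the fibre there is isomorphic to that of $V=\{Q=0\}\subset\mathbb C^n$, with $Q$ as follows. It is a polynomial with an isolated critical point at $0$. The variety $V$ carries a Ricci-flat cone metric $\omega_V=\ddb r^2$, whose dilations are $b\cdot x=(b^{a_1}x_1,\dots,b^{a_n}x_n)$, and $Q(b\cdot x)=b^dQ(x)$. One always has $a_j>1$ and $d>2$. A node is conical of degree $2(n-1)/(n-2)$.

For each such $Q$ there is a complete non-flat Ricci-flat K\"ahler metric $\omega_Q$ on $\mathbb C^n$ with tangent cone $\mathbb C\times V$ at infinity. These metrics are due to Y. Li \cite{li1}, Conlon-Rochon \cite{cr} and Sz\'ekelyhidi \cite{sz1}. We use the construction of \cite{sz1}.

\begin{theorem}\label{th:local}
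Let $\omega_0$ be any K\"ahler metric satisfying (\ref{class}). Let $F$ be a K-stable fibre of $\Phi$ all of whose singular points are conical, and let $p\in F$ be one of degree $d$. Then there is $c_p>0$ such that
$$\big(X,\;c_p(T-t)^{-\frac d{d-1}}\omega(t),\;p\big)\longrightarrow(\mathbb C^n,\omega_Q,0)\qquad(t\to T)$$
in the smooth pointed sense. For every small neighborhood $B$ of $p$,
$$\lim_{t\to T}\,(T-t)^{\frac d{d-1}}\sup_B|\Rm(\omega(t))|=c_p\max|\Rm(\omega_Q)|>0 .$$
Moreover $|\Rm|\le C(T-t)^{-1}$ near each smooth point of $F$. This last statement also holds when $F$ has no singular point.
\end{theorem}

\begin{theorem}\label{th:lef}
Suppose that all fibres of $\Phi$ are K-stable, and that $\Phi$ has critical points, all of them non-degenerate. Then for every $\omega_0$ satisfying (\ref{class}), the limit
$$\lim_{t\to T}\,(T-t)^{2-\frac2n}\max_X|\Rm(\omega(t))|$$
exists and is positive and finite. In every dimension $n\ge3$ there is a projective manifold on which this applies to a non-empty open set of K\"ahler metrics.
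\end{theorem}

For a general pencil of cubic surfaces, the rate is thus $(T-t)^{-4/3}$, and the singularity model is a Ricci-flat metric on $\mathbb R^6$.

\begin{remark}\rm
The rates $(T-t)^{-2+2/k}$ also occur for the degenerate neckpinches of Angenent-Isenberg-Knopf \cite{aik}, and Stolarski \cite{st} constructed Type II singularities from Ricci-flat cones. Those flows have large symmetry groups and specially chosen initial data. For bundles with a smooth K\"ahler-Einstein fibre, the Type I bound is due to Jian-Song \cite{js0}.

The idea that $\omega_Q$ should appear at a critical point of a collapsing fibration is Y. Li's \cite{li2}, who proved this for Calabi-Yau metrics on K3 fibred threefolds. Our iteration over scales follows the method of Sz\'ekelyhidi \cite{sz2} and Chiu-Sz\'ekelyhidi \cite{cs}. The use of stability to exclude non-trivial solitons is modelled on the Fano case, as in \cite{csw}.
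\end{remark}

\section{Proof of Theorem \ref{th:local}: the Type I Scale}

Put $\tau=T-t$ and $m=n-1$. We use $\Delta={\rm tr}_\omega\ddb$ and $|\nabla u|=|\p u|_\omega$. The constants $C,N$ (large) and $c,\alpha$ (small) may change from line to line.

Let $y$ be a coordinate on a disc $\{|y|<1\}\subset Y$ centred at $\Phi(F)$ and containing no other critical value. Write $U$ for its preimage and $F_y$ for the fibres. By (\ref{class}), the K\"ahler form $\theta=\omega_0/T$ equals $\Ric(\Omega)$ on $U$ for some volume form $\Omega$. The flow on $U$ becomes
\begin{equation}\label{ma}
\omega=\tau\theta+\ddb\varphi,\qquad \dot\varphi=\log\frac{\omega^n}{\tau^m\Omega},\qquad\ddot\varphi=\frac m\tau-R .
\end{equation}
On $F_y$ set $\mu_y=\Omega/(i\,dy\wedge d\bar y)$ and $\Gamma=\int_{F_y}\theta^m$. We often use the identity
\begin{equation}\label{fib}
|\nabla y|^2\omega^n=n\,\omega^m\wedge i\,dy\wedge d\bar y .
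\end{equation}
The normalized flow is $\ho(s)=\omega/\tau$, where $s=-\log\tau$.

The next three propositions collect the known results that we need.

\begin{prop}[\cite{zhang,js1,js2,bz,bam,hal,hn,hz}]\label{flow}
Fix $p\in F$.

(a) $-C\le R\le C/\tau$ and $|\nabla y|_\omega\le C$. The fibres have bounded diameter in $(X,\ho)$.

(b) The conjugate heat measure of $(z,t)$ at time $t'<t$ has density at most $C(t-t')^{-n}$, and second moment about $z$ at most $C(t-t')$. The metrics $\ho(s)$ satisfy a uniform Sobolev inequality $W^{1,2}\subset L^{2n/m}$. Their balls of bounded radius have bounded volume, and keep a bounded diameter when $s$ changes by a bounded amount.

(c) There is a conjugate heat flow $\nu_s$ based at $(p,T)$. With respect to $\ho(s)$ it satisfies a uniform Poincar\'e inequality and uniform two-sided Gaussian bounds centred at $p$.

(d) Any sequence $s_i\to\infty$ has a subsequence along which the flows $(X,\ho(s_i+\sigma),p)$, $\sigma\in\mathbb R$, converge to the flow of a shrinking soliton
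$$(Z,\omega_Z,f),\qquad\Ric+\ddb f=\omega_Z .$$
The convergence is pointed Gromov-Hausdorff at each time and smooth on the regular part. The space $Z$ is a normal variety whose singular set has Minkowski codimension at least $4$, and $\nu$ converges to a multiple of $e^{-f}\omega_Z^n$. There is a projective morphism with connected fibres from $Z$ onto a normal affine cone $W$. The field $\xi=\nabla^{1,0}f$ descends to $W$ and acts with positive weights.

(e) The entropy of $Z$ is independent of the sequence. That is, if $f$ is normalized by
\begin{equation}\label{norm}
\Delta f-|\nabla f|^2+f=1,\qquad\text{equivalently}\qquad\int_Z(f-1)e^{-f}\omega_Z^n=0,
\end{equation}
then $I=\int_Ze^{-f}\omega_Z^n$ is independent of the sequence.
\end{prop}

For a bounded $\theta$-psh function $\chi$ on $F_y$, the energy and the Ding functional are
$$E_y(\chi)=\frac1{n\Gamma}\sum_{j=0}^m\int_{F_y}\chi\,(\theta+\ddb\chi)^j\wedge\theta^{m-j},\qquad D_y(\chi)=-\log\int_{F_y}e^{-\chi}\mu_y-E_y(\chi).$$

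\begin{prop}\label{fibre}
(a) {\rm(\cite{ssy,lwx1,bbegz})} There is a unique bounded $\theta$-psh solution of $n(\theta+\ddb\KE)^m=e^{-\KE}\mu_0$ on $F$. This K\"ahler-Einstein space is the Gromov-Hausdorff limit of the nearby K\"ahler-Einstein fibres, and ${\rm Aut}(F)$ is finite.

(b) {\rm(\cite{pt,dgg})} There are $\delta,C>0$ such that for all small $|y|$,
$$D_y(\chi)\ge\delta\big(\sup\chi-E_y(\chi)\big)-C,\qquad\sup\chi\le\frac1\Gamma\int_{F_y}\chi\,\theta^m+C .$$

(c) {\rm(\cite{lwx2,cs}, following \cite{hs})} At a conical point, the isomorphism with the germ of $V$ can be chosen so that the K\"ahler-Einstein metric is $\ddb(r^2+O(r^{2+\alpha}))$, with the corresponding bounds on all derivatives.
\end{prop}

Extend the isomorphism in (c) to coordinates $x$ on $X$, so that $y=e(x)Q(x)$ for a unit $e$. Replacing $x$ by $(e(x)/e(0))^{1/d}\cdot x$ preserves (c) and gives $y=c_0Q(x)$ with $c_0\ne0$. Extend $r$ to a smooth positive function on $\mathbb C^n\setminus0$ with $r(b\cdot x)=|b|r(x)$.

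Write $\Omega=e^{-\psi_0}dx$, where $dx$ is Lebesgue measure scaled so that $dx/(i\,dy\wedge d\bar y)=n\omega_V^m$ on $V$. The equation in (a) then forces $\psi_0+\KE$ to vanish at the singular point. Extending the error term in (c) on dyadic annuli, we regard $\KE$ as a continuous function on $U$. It is smooth off the singular points, and near each of them
\begin{equation}\label{ext}
\psi_0+\KE=\tilde r^2+\Re g,\qquad\tilde r^2=r^2+O(r^{2+\alpha}),
\end{equation}
with $g$ holomorphic and $g(0)=0$. Its first three derivatives are $O(|x|^{-N})$.

There are two model spaces in $\mathbb C\times\mathbb C^n$:
$$N_0=\{(w,x):Q(x)=1\},\qquad N_1=\{(w,x):Q(x)=w\}\cong\mathbb C^n .$$
Set $\ell^2=|w|^2+r^2$. Let $dV$ be the product of $i\,dw\wedge d\bar w$ and the residue volume form on the level sets of $Q$, scaled so that $dV=(\ddb\ell^2)^n$ on $\mathbb C\times V$.

\begin{prop}[\cite{ch,sz1}]\label{models}
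Each $\mathcal N\in\{N_0,N_1\}$ has a complete K\"ahler metric $\ddb\phi_{\mathcal N}$ with volume form $dV$ and $\phi_{\mathcal N}=\ell^2+o(\ell^2)$ as $\ell\to\infty$. On $\{r\ge1\}$ it is uniformly equivalent to the restriction of $|dw|^2+g_1$, where $g_1$ is any metric on $\mathbb C^n\setminus0$ which is homogeneous of degree $2$. For $N_1$ this metric is $\omega_Q$. For $N_0$ it is a product, with potential $|w|^2+\phi_1(x)$ and $\phi_1=O(r^2)$.
\end{prop}

By Evans-Krylov estimates, both metrics have bounded geometry in holomorphic charts at the scale $1+r$.

We also use {\it Savin's theorem} in parabolic form \cite{sav,wang}. Let $\omega'$ be smoothly controlled K\"ahler metrics on a coordinate cylinder, and let $u$ be a smooth solution of $\dot u=\log((\omega'+\ddb u)^n/\omega'^n)+e$. If $\|u\|_{C^0}+\|e\|_{C^k}$ is small, $k\ge 2$, then it bounds the interior $C^k$ norm of $u$ linearly.

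The following elementary lemma controls potentials near the singular points.

\begin{lemma}\label{core}
Suppose that $\psi$ is smooth and psh near $\{|x|\le\delta\}$ over some disc in $Y$, and that $(\ddb\psi)^m\le C\mu_y$ on each fibre. Then on $F_y\cap\{|x|\le\delta\}$,
$$\min_{F_y\cap\{|x|=\delta\}}\psi-C'\delta^\alpha\le\psi\le\max_{F_y\cap\{|x|=\delta\}}\psi .$$
\end{lemma}

\begin{proof}
By continuity we may take $y\neq0$. The upper bound is the maximum principle. A rescaling of $\phi_1$ is a potential on $F_y$ which is $O(r^2)$ and has volume form comparable to $\mu_y$. Comparison of $\psi$ with a large multiple of this potential gives the lower bound.
\end{proof}

Here is the goal of this section. For large $s$ define $\rho(s)$ by $\nu_s\{|y|\le\rho\}=1-e^{-1}$. It is continuous, and $\rho\le C\sqrt\tau$. Set
$$w=y/\rho,\qquad\lambda=\tau/\rho^2,\qquad U_A(s)=\{|w|<A\}.$$

\begin{prop}\label{typeI}
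As $s\to\infty$, $\lambda(s+\sigma)/\lambda(s)\to1$ for each $\sigma$. For each $A$ there are harmonic functions $h=h_s(y)$ such that, uniformly on $U_A(s)$,
$$\dot\varphi-\log\lambda=-\KE+o(1),\qquad\varphi/\tau+\log\lambda-h=\KE+|w|^2+o(1).$$
Also $\lambda(s)|\nabla y|^2_\omega\le C_A$ on $U_A(s)$, at time $s$ and at all later times.
\end{prop}

The proof takes three steps. Norms and Laplacians in it refer to $\ho$ unless stated otherwise.

\vspace{0.1in}
\noindent$\bullet$ {\bf The Fibration on a Tangent Flow}
\vspace{0.1in}

Let $u=\log|w|^2$, extended by a constant outside $U$. By (\ref{fib}),
$$\int_{\{|u|<j\}}|\nabla u|^2\ho^n\le4\pi n\Gamma j .$$
Each of the sets $\{u\le0\}$ and $\{u\ge0\}$ has $\nu$-measure at least $e^{-1}$. Apply the Poincar\'e inequality and then the Sobolev inequality to the truncation of $u$ at $\pm j$. On a ball $B(p,A)$ this gives ${\rm Vol}\{|u|\ge j\}\le C_Aj^{-n/m}$, and hence
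$${\rm Vol}\{|\nabla u|>l\}\le C_A(jl^{-2}+j^{-n/m})\quad\text{for all }j .$$
Optimizing in $j$, we see that $u$ and $\nabla u$ are bounded in $L^q(B(p,A))$ for some $q>1$. Since $u$ is subharmonic there, Moser iteration gives $|w|\le C_A$.

Next solve the heat equation starting from the distance to $p$ at time $s-1$. The solution keeps a bounded gradient for the metrics $\omega/\tau(s)$. By Proposition \ref{flow}(b) it stays within $C$ of its initial value until time $T$. It therefore provides cut-off functions for Bernstein's estimate for the caloric function $w$. We obtain
\begin{equation}\label{grad}
\lambda(s)|\nabla y|_\omega^2\le C_A\quad\text{on }B_{\ho(s)}(p,A),\text{ at time $s$ and later}.
\end{equation}

So along a sequence as in Proposition \ref{flow}(d), $w$ subconverges to a non-constant holomorphic function on $Z$ which vanishes at the base point. By Hurwitz's theorem, each non-empty level set of $w$ is a Hausdorff limit of fibres of $\Phi$. These are connected and have bounded diameter, so the level sets are compact and connected.

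Consequently $w$ descends to an injective function on $W$. Hence $W=\mathbb C$ and $w$ is affine. The zero set of $w$ stays near the base point for all $\sigma\in\mathbb R$, so its orbit under the soliton flow is bounded. It must therefore lie over the vertex. We conclude that for some $k>0$,
\begin{equation}\label{k}
\xi w=kw,\qquad\rho(s_i+\sigma)/\rho(s_i)\to e^{-k\sigma/2}.
\end{equation}
Since $w:Z\to\mathbb C$ is onto, Hurwitz's theorem also shows that $U_A(s)\subset B(p,C_A)$.

With $L=\Delta-\Re\xi$, on $Z_{\rm reg}$ we have
$$L|w|^2=|\nabla w|^2-k|w|^2,\qquad L|\nabla w|^2=|\nabla\nabla w|^2+(1-k)|\nabla w|^2 .$$
The function $w$ has polynomial growth, because $|\nabla f|^2\ge f-C$. Its gradient is locally bounded, and the singular set has zero capacity. So both identities can be integrated against $e^{-f}\omega_Z^n$ using cut-offs. It follows that $k\ge1$, and that $\nabla\nabla w=0$ if $k=1$. In particular $\rho(s-2)\ge2\rho(s)$ for large $s$.

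The probability measures $\ho^m/\Gamma$ on $F$ subconverge to a compactly supported probability measure $\mu$ on $Z$. By the $L^q$ bound, $\nabla u$ converges in $L^1_{\rm loc}$. Hence the Poincar\'e-Lelong formula passes to the limit for Lipschitz test functions. Testing with functions of $f$ and using $\xi u=k$, we find
$$2\pi n\Gamma\int e^{-af}d\mu=ak\int_Ze^{-af}\omega_Z^n,\qquad a>0 .$$
Differentiation at $a=1$ and (\ref{norm}) give $\int fe^{-f}d\mu=0$. Therefore
\begin{equation}\label{two}
\beta:=\int f\,d\mu=\int f(1-e^{-f})\,d\mu\ge0,\qquad I=\frac{2\pi n\Gamma}k\int(1+f)e^{-f}d\mu\le\frac{2\pi n\Gamma}k .
\end{equation}
In either inequality, equality holds exactly when $f=0$ on the support of $\mu$. The formula above determines $f_*\mu$, so $\beta$ is the same on every time slice of the limit.

\vspace{0.1in}
\noindent$\bullet$ {\bf Ricci Potential and Ding Functional}
\vspace{0.1in}

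Let $\chi=\varphi/\tau$ and $v=\p_s\chi=\chi+\dot\varphi$. This is the potential used in \cite{zhang}, divided by $\tau$. It satisfies
\begin{equation}\label{v}
\ddb v=\ho-\Ric,\qquad\p_sv=\Delta v+v-1,\qquad|\Delta v|\le C .
\end{equation}
Let $M_A(s)=\inf_h\sup_{U_A(s)}|v-h|$, where $h$ ranges over harmonic functions of $y$. We claim that $M_A$ is bounded.

By (\ref{v}), $v(s+\sigma)-e^\sigma v(s)$ is bounded for bounded $\sigma$. Thus
$$M_2(s)\le e^2M_1(s-2)+C .$$
Suppose that $M_2(s_i)\to\infty$, and choose almost optimal $h_i$. The function $e^{-\sigma}(v-1)-h_i$ is caloric. Bernstein's estimate with a cut-off in $w$ shows that $(v-h_i)/M_2(s_i)$ is locally uniformly Lipschitz on $U_2$. Any limit is pluriharmonic, and so is a harmonic function of $w$. Hence $M_1(s_i)/M_2(s_i)\to0$.

This proves $M_1(s)\le\frac12M_1(s-2)+C$ for large $s$, so $M_1$ is bounded. Going back a bounded amount of time then bounds each $M_A$.

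We can now take a limit of $v(s_i+\sigma)-e^\sigma h_i$. By (\ref{norm}), $f$ satisfies the two equations in (\ref{v}) along the soliton flow. So the limit differs from $f$ by $e^\sigma$ times a harmonic function of $w$. After adjusting $h_i$,
\begin{equation}\label{vf}
v(s_i+\sigma)-e^\sigma h_i\to f\quad\text{uniformly on }U_A(s_i),\text{ for each }\sigma .
\end{equation}

Define
$$b(s)=\frac1\Gamma\int_Fv\,\ho^m=\frac d{ds}E_0(\chi),\qquad P(s)=b-\log\lambda-E_0(\chi).$$
By (\ref{fib}), on each fibre
\begin{equation}\label{meas}
e^{-\chi}\mu_y=n\lambda e^{-v}|\nabla w|^{-2}\,\ho^m .
\end{equation}
Both $|\nabla w|$ and the oscillation of $v$ are bounded on $F$. So $P\ge D_0(\chi)-C\ge-C$.

On the other hand, (\ref{vf}) gives $b(s_i+\sigma)=e^\sigma h_i(0)+\beta+o(1)$. The term $h_i(0)$ cancels in the increment of $P$, and by (\ref{k}),
$$P(s_i+1)-P(s_i)\to-\beta-(k-1).$$
As $P$ is bounded below, some limit has $\beta=0$ and $k=1$. By (\ref{two}) this means $I=2\pi n\Gamma$. Since $I$ is the same for all limits, (\ref{two}) now shows that {\it every} limit has $k=1$ and $f=0$ on $w^{-1}(0)$.

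In such a limit $\nabla w$ is parallel. The function $f-|w|^2/|\nabla w|^2$ is constant along $\nabla w$ and vanishes on $w^{-1}(0)$. By real analyticity it vanishes identically. Our choice of $\rho$ then gives $|\nabla w|=1$. Thus, as $s\to\infty$, on $U_A(s)$ we have
\begin{equation}\label{prod}
v-h=|w|^2+o(1),\qquad|\nabla w|^2\to1\text{ in }L^1,\qquad|\nabla w|^2\le1+o(1).
\end{equation}
For the last statement, apply the parabolic mean value inequality to the bounded subsolution $(\lambda(s)|\nabla y|_\omega^2-1)_+$, which tends to $0$ in $L^1_{\rm loc}$.

\vspace{0.1in}
\noindent$\bullet$ {\bf Potential Estimate}
\vspace{0.1in}

Let $\Theta_A(s)=\sup_{U_A(s)}|\dot\varphi-\log\lambda|$ and
$$\zeta=\chi+\log\lambda-h=(v-h)-(\dot\varphi-\log\lambda).$$
Then $|\zeta|\le\Theta_2+C$ on $U_2$. Also $\Theta_2(s)\le\Theta_1(s-2)+C$, by (\ref{ma}) and the bound on $R$.

On $F_y$ let $\mathfrak m=\ho^m/\Gamma$, and let $\mathfrak n$ be the probability measure proportional to $e^{-\zeta}\mu_y$. Take $\delta<1$ as in Proposition \ref{fibre}(b). By (\ref{meas}) and (\ref{prod}), for all $0<|w|<2$ outside a set of measure $o(1)$,
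$$\mathfrak n\ge(1-\delta/2)\,\mathfrak m,\qquad C^{-1}\le\int_{F_y}e^{-\zeta}\mu_y\le C .$$
Call these fibres good.

On a good fibre, join $0$ to $\zeta$ by a weak geodesic, and let $\zeta'$ be its velocity at $\zeta$. Then $\zeta'\le\sup\zeta$ and $\int\zeta'd\mathfrak m=E_y(\zeta)$. Convexity of the Ding functional \cite{bern} gives
$$D_y(\zeta)-D_y(0)\le\int\zeta'\,(d\mathfrak n-d\mathfrak m)\le\frac\delta2\big(\sup\zeta-E_y(\zeta)\big).$$
Coercivity now bounds $\sup\zeta-E_y(\zeta)$ and $|D_y(\zeta)|$. So on good fibres
\begin{equation}\label{good}
|\sup\zeta|+\int|\zeta|\,d\mathfrak m\le C .
\end{equation}

The fibre mean $\Gamma^{-1}\int_{F_y}\zeta\theta^m$ has Laplacian at least $-C\rho^2$ in the variable $w$. The mean value inequality, (\ref{good}) and Proposition \ref{fibre}(b) therefore give $\sup_{U_1}\zeta\le C+o(1)\Theta_2$.

In the other direction we have $\Delta\zeta\le n$. By Moser iteration, (\ref{prod}), (\ref{fib}) and (\ref{good}),
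$$\sup_{U_1}\zeta_-\le C+C\int_{U_2}\zeta_-\ho^n\le C+C\int_{U_2}\zeta_-|\nabla w|^2\ho^n+o(1)\Theta_2\le C+o(1)\Theta_2 .$$
Hence $\Theta_1(s)\le C+o(1)\Theta_1(s-2)$. It follows that $\Theta_1$ is bounded, and then so is every $\Theta_A$.

On a unit time interval extend $\zeta$ as $\chi+\log\lambda(s)-e^\sigma h$. It is bounded, and
$$(\p_\sigma-\Delta)\zeta\ge{\rm tr}_{\ho}\theta-C,\qquad(\p_\sigma-\Delta)\log{\rm tr}_{\ho}\theta\le C\,{\rm tr}_{\ho}\theta .$$
The maximum principle, with a cut-off in $w$ and $\sigma$, gives $\ho\ge c(\theta+i\,dw\wedge d\bar w)$ on $U_A$. Since $\rho^2\ho^n/\Omega$ is bounded, $\ho$ is uniformly equivalent to a product metric away from the singular points.

By Evans-Krylov estimates, $\zeta$ subconverges smoothly there to a bounded function on $\{|w|<A\}\times F_{\rm reg}$. By (\ref{meas}) and (\ref{prod}), the limit solves $n(\theta+\ddb\zeta)^m=e^{|w|^2-\zeta}\mu_0$ on each slice. By uniqueness it equals $\KE+|w|^2$. Lemma \ref{core}, applied to $\psi_0+\zeta$, makes the convergence uniform on $U_A$. Together with (\ref{grad}), (\ref{k}) and (\ref{prod}), this proves Proposition \ref{typeI}.

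\section{Proof of Theorem \ref{th:local}: the Type II Scale}

It remains to carry the information of Proposition \ref{typeI} down to the scale of the curvature, and to show that $\lambda$ converges. There are again three steps.

\vspace{0.1in}
\noindent$\bullet$ {\bf Regularity near the Models}
\vspace{0.1in}

On $\mathcal N=N_0$ or $N_1$, consider smooth strictly psh solutions of
\begin{equation}\label{loc}
\dot\Psi=\log\frac{(\ddb\Psi)^n}{dV}\qquad\text{on }P(R)=\{\ell<R\}\times(-R^2,0].
\end{equation}
Let $G$ be the Lie group of maps $A(w,x)=(cw,A'x)$ preserving $\mathcal N$, where $A'$ is a polynomial automorphism commuting with the dilations. Then $A^*dV=J(A)dV$ for a constant $J(A)$. For $\gamma>0$ and pluriharmonic $H$, the transformation
\begin{equation}\label{ren}
\Psi\mapsto\gamma\Psi(A\,\cdot\,,t/\gamma)+H+t\log(\gamma^nJ(A))
\end{equation}
preserves (\ref{loc}). We call it a {\it renormalization}. Its {\it size} is the distance of $(\gamma,A)$ from the identity.

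\begin{lemma}\label{small}
Let $\Psi_i$ solve (\ref{loc}) with $\Psi_i-\phi_{\mathcal N}=o(R_i^2)$ on $P(R_i)$, and let $1\le R_i'\le R_i$. Then, after renormalizations of size $o(1)$, we have $\Psi_i-\phi_{\mathcal N}=o(R_i'^2)$ on $P(R_i')$.
\end{lemma}

\begin{proof}
We need two preliminary facts.

First, a solution $h$ of the heat equation on the regular part of the unit cylinder in $\mathbb C\times V$, with $|h|\le1$, extends continuously across $\mathbb C\times0$. Separation of variables gives
\begin{equation}\label{taylor}
|h-q|\le C(\ell^2+|t|)^{1+\alpha}
\end{equation}
near the origin, where $q$ is a bounded sum of homogeneous caloric functions of degree at most $2$. Non-constant homogeneous harmonic functions on $V$ have degree greater than $1$. By \cite[Theorem 2.14]{hs}, those of degree at most $2$ are spanned by real parts of polynomials and by functions $\Xi(r^2)$, with $\Xi$ a real holomorphic field commuting with the dilations. Such a field extends to $\mathbb C^n$, and it preserves $Q$ after subtracting a multiple of the Euler field. Since $d\neq1$, in both models every such $q$ can be written as
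$$q=a\ell^2+\Xi(\ell^2)+H+a't,\qquad\Xi\in{\rm Lie}(G),$$
with $H$ the real part of a polynomial.

Second, $\Xi(\phi_{\mathcal N}-\ell^2)=o(\ell^2)$ for $\Xi\in{\rm Lie}(G)$. On $\{r\ge\delta\ell\}$ this follows from Proposition \ref{models} by interpolation. Both $\phi_{\mathcal N}$ and $\Xi\phi_{\mathcal N}$ have constant Laplacian, and $|\Xi|=O(\ell)$. Two applications of the Cheng-Yau gradient estimate give $|\nabla(\Xi\phi_{\mathcal N})|=O(\ell)$. Each point with $r\le\delta\ell$ is within $C\delta\ell$ of $\{r\ge\delta\ell\}$ along its fibre. Letting $\delta\to0$ proves the assertion.

Now rescale $P(R)$ to unit size, and let $\phi$ be the rescaled $\phi_{\mathcal N}$. Apply (\ref{ren}) to $\phi$ with $\gamma=1+\eps a$, $A=\exp(\eps\Xi)$ and the function $\eps H$. For each $q$ as above we get an {\it exact} solution
\begin{equation}\label{exact}
\phi^{\eps,q}=\phi+\eps q+o(\eps)\qquad(\eps\to0,\ R\to\infty).
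\end{equation}
The error is uniform on the whole cylinder. The coefficient of $t$ is the right one because $q$ is caloric.

We claim that there are $\kappa,\eps_0,R_0$ with the following property. If $R\ge R_0$, $\eps\le\eps_0$ and $|\Psi-\phi_{\mathcal N}|\le\eps R^2$ on $P(R)$, then a renormalization of size at most $C\eps$ achieves
$$|\Psi-\phi_{\mathcal N}|\le\tfrac12\eps(\kappa R)^2\quad\text{on }P(\kappa R).$$
The lemma follows by iterating this claim, since the sizes form a geometric series.

Fix $\kappa$ small in terms of the constants in (\ref{taylor}). Suppose that the claim fails along a sequence with $\eps\to0$ and $R\to\infty$. Rescale, and put $u=(\Psi-\phi)/\eps$. By Savin's theorem, $u$ subconverges smoothly on $\{r>0\}$ to a caloric function $h$ on $\mathbb C\times V$ with $|h|\le1$.

The convergence is also uniform near $\{r=0\}$. Fix $(w_0,t_0)$ and $\eta>0$. Choose $\sigma$ so that $h$ is within $\eta/2$ of $h(w_0,0,t_0)$ when $|w-w_0|,r\le\sigma$ and $|t-t_0|\le\sigma^2$. The function
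\begin{equation}\label{barrier}
q_1=h(w_0,0,t_0)+\eta+\frac3{\sigma^2}\Big(|w-w_0|^2+t_0-t-\frac2mr^2\Big)
\end{equation}
is caloric. For $\delta$ small, it eventually exceeds $u$ by a definite amount on the parabolic boundary of
$$\{|w-w_0|\le\sigma,\ r\le\delta,\ t_0-\sigma^2\le t\le\min(t_0+\delta^2,0)\}.$$
Comparison of $\Psi$ with $\phi^{\eps,q_1}$ gives $u\le q_1+o(1)$ inside this set. The lower bound is symmetric. Hence $u\to h$ locally uniformly.

By (\ref{taylor}) and (\ref{exact}), we now have $|\Psi-\phi^{\eps,q}|\le\frac14\eps\kappa^2$ on the cylinder of radius $2\kappa$. Applying the inverse of the renormalization which defines $\phi^{\eps,q}$ gives a contradiction.
\end{proof}

\noindent$\bullet$ {\bf Convergence of the Base Scale}
\vspace{0.1in}

From now on $\lambda>0$ is a free parameter. Let $\Lambda\ge4$ exceed the constant $C_2$ of Proposition \ref{typeI}. Call the cylinder
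$$\mathcal C(y_0,\tau_0,\lambda)=\{\lambda|y-y_0|^2<\tau_0,\ 0<\tau\le\tau_0\}$$
{\it $\eps$-flat} if on it $\lambda|\nabla y|_\omega^2\le\Lambda$ and, for some harmonic $H(y)$,
$$\big|\varphi-\tau(\KE-\log\lambda)-\lambda|y-y_0|^2-H\big|\le\eps\tau_0 .$$
Integrate the formula for $\dot\varphi$ in Proposition \ref{typeI} in time. Dominated convergence applies because $|\ddot\varphi|\le C/\tau$. We find that
\begin{equation}\label{start}
\mathcal C(y_0,\tau(s),\lambda(s))\text{ is }o(1)\text{-flat as }s\to\infty,\text{ uniformly for }|y_0|\le\rho(s).
\end{equation}

\begin{lemma}\label{large}
There are $\kappa\in(0,\frac14)$ and $c,\eps_0>0$ with the following property. Let $\mathcal C(y_0,\tau_0,\lambda)$ be $\eps$-flat, and put $\rho=(\tau_0/\lambda)^{1/2}$. If $(|y_0|+\rho)^c\le\eps\le\eps_0$, then $\mathcal C(y_0,\kappa^2\tau_0,\lambda')$ is $\frac\eps2$-flat for some $\lambda'$ with $|\log(\lambda'/\lambda)|\le C\eps$.
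\end{lemma}

\begin{proof}
We argue along a sequence with $\eps\to0$, for constants $\kappa$ and $c$ fixed below. Rescale so that $\tau_0=1$, and let $w=(y-y_0)/\rho$. Absorb $H$ and $\tau\log\lambda$ into $\varphi$. Then
$$\dot\varphi=\log\frac{\rho^2\omega^n}{\tau^m\Omega},\qquad|u|\le1\quad\text{for}\quad u=\frac{\varphi-\tau\KE-|w|^2}\eps .$$
The bound on $\ddot\varphi$ gives $|\dot\varphi|\le C(1+|\log\tau|)$. The lower bound on $R$ then gives $\rho^2\omega^n\le C\Omega$. By (\ref{fib}), $\omega^m\le C\mu_y$ on the fibres. So Lemma \ref{core} applies to $\tau\psi_0+\varphi$ at all times.

\vspace{0.05in}
{\it A comparison principle.} Let $\epsilon_1=|y_0|+\rho$ and
$$\omega'=\tau(\theta+\ddb\KE)+i\,dw\wedge d\bar w .$$
Read $|x|$ as a fixed positive constant away from the singular points. By (\ref{ext}) and the K\"ahler-Einstein equation,
$$\frac{\rho^2\omega'^n}{\tau^m\Omega}=e^{-\KE}+O(\epsilon_1|x|^{-N}).$$
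Take $N$ large and set $\delta_0=\epsilon_1^{1/(2N)}$. On $\{|x|\ge\delta_0\}$ the error is $O(\epsilon_1^{1/2})$. There we also have
$$C\omega'\ge\tau\theta+i\,dw\wedge d\bar w,\qquad\Delta'|w|^2=1+o(1),$$
where $\Delta'$ is the Laplacian of $\omega'$. Near a singular point it follows that $\Delta'(\tau\tilde r^2)=m+o(1)$.

Set $\eta=\delta_0^{\alpha/2}$, with $\alpha$ small enough for Lemma \ref{core} and for the H\"older bound on $\KE$ given by (\ref{ext}). Choose $c$ so that $\eps\ge\eta^{1/4}$.

Let $B$ be a fixed smooth function of $(w,t)$, defined on the whole fibres over a closed cylinder in $(w,t)$. Alternatively, restrict to $\{|x|\le\delta\}$ with $\delta$ fixed, and allow $B$ to contain a multiple of $\tau\tilde r^2$. Suppose that $(\p_t-\Delta')B\ge1$ on $\{|x|\ge\delta_0\}$, and that $u\le B$ on the parabolic boundary. We claim that
$$u\le B+o(1)\quad\text{everywhere}.$$

Let $\vartheta\le0$ equal $\log|x|^2$ near the singular points and be smooth elsewhere, so that $\ddb\vartheta\ge-C\theta$. Consider the maximum of $\eps(u-B)+\eta\vartheta$ over $\tau\ge\eta^{1/2}$.

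It is not attained in $\{|x|\le\delta_0\}$. Indeed, by Lemma \ref{core} we can move within the fibre to $\{|x|=2\delta_0\}$ while losing at most $C\eta^2$ in the first term, and this gains at least $\eta$ in the second.

At an interior maximum with $|x|>\delta_0$, the equation would give
$$\eps(\p_t-\Delta')B\le C(\eps^2+\eta/\tau+\epsilon_1^{1/2})=o(\eps),$$
which is impossible. So the maximum is on the parabolic boundary and is at most $0$. Since $\eta|\log\delta_0|=o(\eps)$, the claim holds on $\{|x|\ge\delta_0,\ \tau\ge\eta^{1/2}\}$. Lemma \ref{core} extends it to smaller $|x|$, and the bound on $\dot\varphi$ extends it to smaller $\tau$. The same proof, with $-\eta\vartheta$, works for lower barriers.

\vspace{0.05in}
{\it The linear limit.} By Savin's theorem, $u$ subconverges smoothly on $\{|w|<1\}\times F_{\rm reg}$, for $0<\tau<1$, to a bounded solution of
$$\p_th=\Delta_wh+\tau^{-1}\Delta_Fh .$$
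This extends continuously over the conical points.

The first non-zero eigenvalue $\beta_1$ of $-\Delta_F$ exceeds $1$. Indeed, eigenfunctions on the Ricci limit space $F$ are Lipschitz, so the Bochner formula can be integrated. It gives $\beta_1\ge1$, and equality would produce a holomorphic vector field on $F$.

The fibre mean $h_0$ of $h$ is caloric in $w$. The function $\tau^{-\beta_1}\|h-h_0\|_{L^2(F)}$ is subcaloric in $w$ and is $O(\tau^{-\beta_1})$. By the Gaussian decay of the heat kernel of the disc, it is bounded on $\{|w|\le\frac34\}$. Moser iteration then gives $|h-h_0|\le C\tau^{\beta_1}$ for $|w|\le\frac12$. So $h$ is continuous up to $\tau=0$ there. Taylor expansion of $h_0$ yields a harmonic polynomial $H_1(w)$ and a number $|a|\le C$ with
\begin{equation}\label{lin}
\big|h-H_1-a(|w|^2-\tau)\big|\le C(\kappa^3+\kappa^{2\beta_1})\le\tfrac14\kappa^2
\end{equation}
on $\{|w|\le2\kappa,\ \tau\le\kappa^2\}$, once $\kappa$ is small.

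The convergence $u\to h$ is uniform on this set. Near a singular point with $\tau>0$, use the comparison principle with the barrier (\ref{barrier}), replacing $\frac2mr^2$ by $3\tau\tilde r^2$. Near $\tau=0$, use the barrier
$$h_0|_{w=w_0,\tau=0}+\eta'+\frac3{\sigma^2}\big(|w-w_0|^2+2(\delta-\tau)\big)\quad\text{on }\{|w-w_0|\le\sigma,\ \tau\le\delta\},$$
choosing $\eta'$, $\sigma$ and $\delta$ small in this order.

Now take $\lambda'=(1+\eps a)\lambda$. This changes the model potential by $\eps a(|w|^2-\tau)+O(\eps^2)$. So (\ref{lin}) gives the required bound on $\varphi$.

\vspace{0.05in}
{\it The gradient bound.} Let $\delta=(4\Lambda)^{-2}$, and require $\kappa^2\le\delta/2$. For $\tau\le\delta$, the function
$$\big(|\nabla w|^2-1-4\Lambda|w|^2-4\Lambda^2(\delta-\tau)\big)_+$$
extended by zero outside $\{|w|\le\frac12\}$, is a subsolution of the heat equation on $X$. At $\tau=\delta$ it tends to $0$ in $L^1$, by smooth convergence away from the singular points and the bound $\rho^2\omega^n\le C\Omega$. By the heat kernel bound it tends to $0$ uniformly for $\tau\le\delta/2$. So $|\nabla w|^2\le2$ on the new cylinder, which suffices since $\lambda'/\lambda\to1$.
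\end{proof}

\begin{prop}\label{flat}
There is $\lambda_\infty\in(0,\infty)$ such that $\mathcal C(0,\tau,\lambda_\infty)$ is $o(1)$-flat as $\tau\to0$. For any sequences $y_i\to0$ and $\tau_i\to0$, there are $\lambda_i$ with $\tau_i/\lambda_i\to0$ such that $\mathcal C(y_i,\tau_i,\lambda_i)$ is $o(1)$-flat.
\end{prop}

\begin{proof}
Start from (\ref{start}) and iterate Lemma \ref{large}. Each step multiplies $\rho$ by at most $2\kappa$.

For $y_0=0$ we may therefore multiply $\eps$ by $\max(\frac12,(2\kappa)^c)<1$ at each step. The changes in $\log\lambda$ are then summable, which gives the first statement.

For the second, (\ref{start}) applies directly if $|y_i|$ is at most the value of $\rho(s)$ at $\tau=\tau_i$. Otherwise start at an earlier time with $\rho(s)=|y_i|$, and iterate with a fixed $\eps=\eps_i\to0$ satisfying $\eps_i\ge(2|y_i|)^c$. In both statements, passing to intermediate scales only multiplies $\eps$ by a constant.
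\end{proof}

\noindent$\bullet$ {\bf Curvature Estimate}
\vspace{0.1in}

Let $(z_i,t_i)\to(z,T)$ with $z\in F$. Apply Proposition \ref{flat} to the cylinders centred at $y(z_i)$ of height $2(T-t_i)$. Rescale so that $\tau=1$ at $t_i$, and set $\rho_i=((T-t_i)/\lambda_i)^{1/2}$ and $w=y/\rho_i$. Normalize $\varphi$ as in the proof of Lemma \ref{large}. We pass to subsequences freely.

If $z$ is a smooth point of $F$, Savin's theorem bounds the rescaled curvature at $(z_i,t_i)$. This proves the last statement of Theorem \ref{th:local}.

Let $z=p$ be singular. After rotating $w$, a neighborhood of $p$ is part of the hypersurface $\{w=|c_0|\rho_i^{-1}Q(x)\}$. This is $N_1$ dilated by the factor
$$b_i=(\rho_i/|c_0|)^{1/(d-1)}\to0 .$$
The potential $\Psi=\tau\psi_0+\varphi+m\int_{t_i}^t\log\tau$ solves the equation in (\ref{loc}). Write $w_i=w(z_i)$ and $r_i=r(z_i)$. If $\sigma_i\to0$ slowly enough, then flatness and (\ref{ext}) give
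\begin{equation}\label{cone}
\Psi=|w-w_i|^2+r^2+o(\sigma_i^2)\quad\text{for }|w-w_i|,\,r\le\sigma_i,\ \ 0\le t_i-t\le\sigma_i^2,
\end{equation}
up to a time-independent pluriharmonic function. We show that $r_i^2|\Rm|(z_i,t_i)$ is bounded.

\vspace{0.05in}
{\it Case 1: (\ref{cone}) holds with $r_i\ll\sigma_i\ll|w_i|$.} This covers the case where $w_i$ stays away from $0$. Use the coordinates
$$x'=(w_i/w)^{1/d}\cdot x,\qquad w'=\int_{w_i}^w(\tilde w/w_i)^{m/d}\,d\tilde w .$$
They identify the region with part of a copy of $N_0$, dilated by the factor $|Q(x(z_i))|^{1/d}\le Cr_i$. They preserve $dV$, because the residue form on the level sets of $Q$ has degree $m$. They change $|w-w_i|$ and $r$ by factors $1+o(1)$.

So Lemma \ref{small} for $N_0$ applies, and we use it down to the scale $Cr_i$. At this scale the model has bounded geometry around $z_i$. Savin's theorem gives $|\Rm|\le Cr_i^{-2}$.

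\vspace{0.05in}
{\it Case 2: $w_i\to0$.} Let $\sigma_i'=2(|w_i|+r_i+b_i)$, and take $\sigma_i\gg\sigma_i'$. Apply Lemma \ref{small} for $N_1$ down to the scale $\sigma_i'$. If $|w_i|\le C(r_i+b_i)$, Savin's theorem gives $|\Rm|\le C(r_i+b_i)^{-2}$. Otherwise $|w_i|\gg r_i+b_i$. Then by Proposition \ref{models} the renormalized solution satisfies (\ref{cone}) for some new $\sigma_i$ with $r_i\ll\sigma_i\ll|w_i|$, and Case 1 applies.

\vspace{0.05in}
The sequence was arbitrary. So on a neighborhood $B$ of $p$ the original flow satisfies
\begin{equation}\label{decay}
|\Rm|\le\frac C{(T-t)\,r^2}.
\end{equation}

Finally take $z_i=p$ and $\lambda_i=\lambda_\infty$. Apply Lemma \ref{small} for $N_1$ with any fixed $R'$, followed by Savin's theorem. The renormalizations tend to the identity. So in the coordinates $b_i^{-1}\cdot x$, the metrics
$$\frac{\omega(t_i)}{b_i^2(T-t_i)}=c_p(T-t_i)^{-\frac d{d-1}}\omega(t_i),\qquad c_p=(|c_0|^2\lambda_\infty)^{\frac1{d-1}},$$
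converge smoothly to $\omega_Q$ on compact subsets of $\mathbb C^n$. In the same coordinates, (\ref{decay}) bounds their curvature by $Cr^{-2}$ on all of $B$. Hence the supremum of their curvature over $B$ converges to $\max|\Rm(\omega_Q)|$.

This completes the proof of Theorem \ref{th:local}.

\section{Proof of Theorem \ref{th:lef}}

A non-degenerate critical point is a node of its fibre. It is conical, with $r$ proportional to $|x|^{(n-2)/(n-1)}$ on $V$. So $d=2(n-1)/(n-2)$ and $d/(d-1)=2-2/n$.

Apply Theorem \ref{th:local} to every fibre. By compactness, the curvature is $O((T-t)^{-1})$ outside small neighborhoods of the finitely many nodes. Since $2-2/n>1$, the required limit equals $(\max_pc_p)\max|\Rm(\omega_Q)|$.

For the examples, let $X\subset\mathbb P^n\times\mathbb P^1$ be the total space of a Lefschetz pencil of hypersurfaces of degree $e$. Take $e=3$ for $n=3,4,5$, and $e=n$ for $n\ge6$. The smooth and the nodal members are K-stable, by \cite{oss,lx,liu} for cubics and by \cite{fuj,df} for $n\ge6$.

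The space $H^{1,1}(X)$ is spanned by the two hyperplane classes $H_1$ and $H_2$, and $c_1(X)=(n+1-e)H_1+H_2$. A K\"ahler class $2\pi(aH_1+bH_2)$ satisfies (\ref{class}) exactly when $b>T=a/(n+1-e)$. This condition is open and non-empty, which proves Theorem \ref{th:lef}.

\section{Further Remarks}

\begin{itemize}

\item Since $d>2$, the exponent $d/(d-1)$ lies strictly between $1$ and $2$. So near the fibres considered here, the bound $C(T-t)^{-2}$ of \cite{zhang} holds for the whole curvature tensor. By Theorem \ref{th:lef}, no smaller exponent works in all dimensions.

\item Other exponents and models do occur. Let $n$ be large and $2\le k\le n-6$. For general $c_j$, the hypersurface
$$x_0^{n-k}\sum_{j=1}^nx_j^k+\sum_{j=1}^nc_jx_j^n=0$$
in $\mathbb P^n$ has a single singular point. Its germ is the cone over a Fermat hypersurface, which is K\"ahler-Einstein (see \cite{zhuang}). The singular hypersurface is K-stable by \cite{lz}. For a general pencil through it, Theorem \ref{th:local} gives the exponent $\frac{k(n-1)}{n(k-1)}$ at that point.

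\item We do not treat K-unstable fibres, or singularities whose germ differs from its metric tangent cone. In the first case the soliton field can act on the fibre, and its weights should enter the rate. In the second, one may expect logarithmic factors.

\end{itemize}

\end{document}
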